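\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\newtheorem{alg}[theorem]{Algorithm}
\numberwithin{equation}{section}

\newcommand{\alt}{\operatorname{alt}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\PH}{\mathsf{PH}}
\newcommand{\SP}{\#\mathsf{P}}
\newcommand{\ParP}{\oplus\mathsf{P}}
\newcommand{\EQ}{\mathrm{EQ}}

\title[Hidden equalities of Littlewood--Richardson coefficients]{Hidden equalities and the exponential complexity\\ of Littlewood--Richardson coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, unless the polynomial hierarchy collapses, there are equalities between Littlewood--Richardson (LR) coefficients which no bijection of polynomial cost exhibits. This holds for tableaux, hives, puzzles and every other LR rule, in contrast with the twelve symmetries under $\mathbb Z_2\times D_3$. Under the same hypothesis, deciding whether two LR coefficients are equal is not in the polynomial hierarchy, even for unary input. Both results follow from two unconditional constructions. First, every integer $K\ge2$ is an LR coefficient whose outer shape is a staircase with $(\log K)^{1+o(1)}$ rows. Second, modulo any fixed prime and up to sign, the number of solutions of a Boolean circuit of size $s$ is the number of puzzles with a prescribed boundary of side $s^{1+o(1)}$. The second construction also determines the exponent in the complexity of LR coefficients. Under the randomized exponential time hypothesis, even their parity requires time $2^{n^{1-o(1)}}$ for puzzles of side $n$, and $\exp(N^{1/2-o(1)})$ for partitions with $N$ boxes. These bounds match the upper bounds $2^{O(n)}$ and $\exp(O(\sqrt N))$, and the exponent $1/2$ is optimal for Kronecker coefficients as well.
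\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to decide whether every equality between two Littlewood--Richardson (LR) coefficients can be explained by an efficient bijection. Pak and Vallejo \cite{PV1,PV2} began the study of the computational cost of bijections between LR objects. Azenhas, Conflitti and Mamede \cite{ACM} realized the twelve classical symmetries by an action of $\mathbb Z_2\times D_3$ on tableaux, hives and puzzles. A subgroup of index two acts by simple maps. The other six symmetries are called \emph{hidden}, and reduce to the Sch\"utzenberger involution.

These six symmetries are hidden in a mild sense, since all of them have bijections of polynomial cost, and since a change of model can reveal some of them \cite{TY}. We prove, under a standard hypothesis, that there are equalities which stay hidden from every efficient bijection in every model. The same method gives essentially the exact cost of computing an LR coefficient.

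\subsection{Symmetries and equalities of LR coefficients}
The LR coefficients are defined by $s_\mu s_\nu=\sum_\lambda c^\lambda_{\mu\,\nu}s_\lambda$. A \emph{triple of size $n$} is a triple $t=(\mu,\nu;\lambda)$ of partitions inside a rectangle $d\times(n-d)$, and we put $c(t):=c^\lambda_{\mu\,\nu}$. Each partition is written as its boundary $01$--word of length $n$. Thus the input is unary, and $c(t)$ counts Knutson--Tao--Woodward puzzles of side $n$ \cite{KTW}.

For a square rectangle, consider the group of \emph{all} permutations of the triples which preserve $c$. The twelve symmetries belong to this group, and \cite{ACM} lifts them to efficient bijections on LR tableaux. One would like to do the same for the whole group, or at least to list identities from which all its elements can be derived. In Theorem \ref{th:hidden} we show that, unless the polynomial hierarchy $\PH$ collapses,
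\begin{enumerate}
\item[(i)] the problem of deciding whether $c(t)=c(t')$ is not in $\PH$, and
\item[(ii)] for every LR rule, there are equalities $c(t)=c(t')$ such that no Boolean circuit of polynomial size maps the objects counted by $c(t)$ bijectively onto those counted by $c(t')$.
\end{enumerate}
The circuit in (ii) is allowed to depend on $t$ and $t'$ in an arbitrary way. By (i), no efficiently checkable list of symmetries and reduction formulas yields all equalities by derivations of polynomial length.

Problems of the form (i) were studied by Chan and Pak \cite{CP} under the name of coincidence problems. They settled several of them, including the one for Kronecker coefficients, and left the LR case open. Their proof for Kronecker coefficients uses a parsimonious reduction from satisfiability. If $\mathsf P\ne\mathsf{NP}$, no such reduction exists for LR coefficients, whose vanishing is decidable in polynomial time, see \cite{BI}.

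\subsection{The values and the residues of LR coefficients}
The proof combines two unconditional results. In Theorem \ref{th:values} we write every integer $K\ge 2$ as
\begin{equation}\label{eq:introvalue}
K=c^{(d,d-1,\dots,1)}_{\mu\,\nu},\qquad d\le(\log K)^{1+o(1)},
\end{equation}
within a family of triples whose coefficients are easy to evaluate. The use of continued fractions for such a purpose goes back to Kravitz and Sah \cite{KS}, who counted linear extensions.

Let $\#\Phi$ be the number of satisfying assignments of a Boolean circuit $\Phi$ of size $s$, and fix a prime $p$. In Theorem \ref{th:residues} we construct a triple $t$ with
\begin{equation}\label{eq:introres}
c(t)\equiv\pm\#\Phi \pmod p,\qquad\text{of size}\quad n\le s\cdot2^{O(\sqrt{\log s})}.
\end{equation}
The key point is that, modulo $p$, the character of the Steinberg module is a power of the Vandermonde determinant. It therefore cancels the denominators of Schur polynomials, and what remains is a signed count of numerical matchings. Numerical matchings are a classical source of hardness \cite{GJ}, and related partition problems were applied to symmetric group characters in \cite{IPP}. To keep the numbers almost linear in $s$, we combine the routing of permutations \cite{Ben} with the convexity argument of Behrend \cite{Beh}. Behrend's construction has been used before in tight reductions to number problems, for instance in \cite{ABHS}.

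\subsection{The cost of computing an LR coefficient}
Narayanan \cite{Nar} proved that LR coefficients are $\SP$-hard when the parts are written in binary. His parts are exponentially large, so this says nothing about the cost in terms of $n$. Pak and Panova conjectured $\SP$-hardness for unary input \cite[Conjecture 8.1]{PP}, \cite[Conjecture 5.14]{Pan}, and the recent preprint \cite{Two} appeals to unary hardness under Turing reductions. We do not use it. A polynomial reduction by itself excludes time $2^{n^\varepsilon}$ only for some small $\varepsilon$, and does not settle the coincidence problem \cite{CP}.

Because \eqref{eq:introres} is almost linear, it gives the correct exponent. Under the randomized exponential time hypothesis, the running times
\[
2^{O(n)}\qquad\text{and}\qquad\exp(O(\sqrt N)),\quad N:=|\lambda|+|\mu|+|\nu|,
\]
cannot be improved to $2^{O(n^{1-\varepsilon})}$ or to $\exp(O(N^{1/2-\varepsilon}))$ for any $\varepsilon>0$, even if one only asks whether $c^\lambda_{\mu\,\nu}$ is odd (Theorem \ref{th:time}).

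\subsection{Organization} Section \ref{sec:pre} collects what we need on tableaux, alternants and complexity classes. In Section \ref{sec:values} we count the LR tableaux of a family of staircase triples and prove \eqref{eq:introvalue}. Section \ref{sec:residues}, in four subsections, is devoted to \eqref{eq:introres}. We deduce the optimal running times in Section \ref{sec:time}, and the existence of hidden equalities in Section \ref{sec:hidden}.

\section{Preliminaries on tableaux, alternants and complexity}\label{sec:pre}

\subsection{The recording matrix of an LR tableau}
Let $\lambda,\mu,\nu$ have at most $d$ parts. An LR tableau of shape $\lambda/\mu$ and content $\nu$ is determined by its recording matrix $(a_{ij})$, where $a_{ij}$ is the number of letters $j$ in row $i$. The matrices which occur are the lower triangular $d\times d$ matrices of nonnegative integers such that
\begin{equation}\label{eq:margins}
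\sum_j a_{ij}=\lambda_i-\mu_i,\qquad \sum_i a_{ij}=\nu_j,
\end{equation}
and, for all $1\le j\le i<d$,
\begin{align}
\mu_{i+1}+\sum_{l\le j}a_{i+1,l}&\le\mu_i+\sum_{l<j}a_{il},\label{eq:column}\\
\nu_{j+1}-\sum_{l>i+1}a_{l,j+1}&\le\nu_j-\sum_{l>i}a_{lj}.\label{eq:ballot}
\end{align}
Here \eqref{eq:column} is the strictness of the columns and \eqref{eq:ballot} is the Yamanouchi condition, see \cite{PV1}. A tableau for a triple $t$ of size $n$ has at most $n^2$ boxes and uses at most $n$ letters, so that
\begin{equation}\label{eq:bound}
c(t)\le n^{n^2}.
\end{equation}

\subsection{Alternants and products of Schur functions}\label{sub:alt}
We refer to \cite[Chapter I]{Mac}. Fix $k$ variables and put $\delta:=(k-1,\dots,1,0)$. For a set $A=\{\alpha_1>\dots>\alpha_k\}$ of nonnegative integers, let
\[
\alt(A):=\det(x_i^{\alpha_j}),\qquad \kappa(A):=(\alpha_1,\dots,\alpha_k)-\delta .
\]
Then $\kappa(A)$ is a partition, and $\Delta\, s_{\kappa(A)}=\alt(A)$ with $\Delta:=\prod_{i<j}(x_i-x_j)$. Hence the coefficient of $s_{\kappa(A)}$ in a symmetric function $F$ is the coefficient of $x_1^{\alpha_1}\cdots x_k^{\alpha_k}$ in $\Delta\, F(x_1,\dots,x_k)$.

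Placing diagrams $\kappa^1,\dots,\kappa^l$ corner to corner, with no common row or column, gives a skew shape $\lambda/\mu=\kappa^1*\dots*\kappa^l$ with $s_{\lambda/\mu}=s_{\kappa^1}\cdots s_{\kappa^l}$. The coefficient of $s_\nu$ in this product is thus the single LR coefficient $c^\lambda_{\mu\,\nu}$. The numbers of rows and of columns add under $*$.

\subsection{Complexity classes and hypotheses}\label{sub:cc}
The size of a Boolean circuit is its number of inputs and gates, all gates having fan-in at most two. For a prime $p$, the class $\mathsf{Mod}_p\mathsf P$ consists of the languages $\{x: p\nmid f(x)\}$ with $f\in\SP$, and $\ParP:=\mathsf{Mod}_2\mathsf P$. Deciding whether $p\nmid\#\Phi$ is complete for $\mathsf{Mod}_p\mathsf P$ under many-one reductions.

Write $\PH=\bigcup_j\Sigma_j$. Toda \cite{Toda} proved that $\PH\subseteq\mathsf{BPP}^{\ParP}$, and $\mathsf{BPP}\subseteq\Sigma_2$ holds relative to every oracle \cite{Lau}. Therefore
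\begin{equation}\label{eq:toda}
\ParP\subseteq\Sigma_j\quad\Longrightarrow\quad\PH=\Sigma_{j+2}.
\end{equation}

The \emph{randomized exponential time hypothesis} (rETH) states that, for some $\eta>0$, no bounded-error randomized algorithm solves $3$-SAT on $v$ variables in time $O(2^{\eta v})$. We use two results about it.
\begin{enumerate}
\item[(E1)] If $3$-SAT, restricted to formulas with at most one solution, has a randomized algorithm of time $O(2^{\eta v})$ for every $\eta>0$, then rETH fails \cite{CIKP}.
\item[(E2)] For every $\eta>0$, a $3$-CNF formula on $v$ variables can be written, in time $2^{\eta v}v^{O(1)}$, as a disjunction of at most $2^{\eta v}$ $3$-CNF formulas on the same variables, each with $O_\eta(v)$ clauses \cite{IPZ}.
\end{enumerate}

\section{Staircase triples and the values of LR coefficients}\label{sec:values}

\subsection{The LR tableaux of a staircase triple}
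\begin{definition}\label{def:stair}
Let $w=w_1\cdots w_\ell$, $\ell\ge0$, be a word in the two symbols $\le$ and $\ge$, and put $d:=\ell+3$. The \emph{staircase triple} $t_w=(\mu,\nu;\lambda)$ is given by $\lambda:=(d,d-1,\dots,1)$, $\mu_d=\nu_d:=0$, and
\[
(\mu_i-\mu_{i+1},\ \nu_i-\nu_{i+1}):=
\begin{cases}
(1,1)&\text{if } i=1\text{ or }i=d-1,\\
(0,1)&\text{if } 2\le i\le d-2\text{ and }w_{i-1}\text{ is }\ge,\\
(1,0)&\text{if } 2\le i\le d-2\text{ and }w_{i-1}\text{ is }\le.
\end{cases}
\]
It fits in the $d\times d$ square, and so has size $2d$.
\end{definition}

\begin{proposition}\label{prop:fence}
The coefficient $c(t_w)$ is the number of $01$--sequences $(\epsilon_2,\dots,\epsilon_{d-1})$ such that $\epsilon_i\;w_{i-1}\;\epsilon_{i+1}$ for $2\le i\le d-2$.
\end{proposition}

\begin{proof}
One has $\mu+\nu-\lambda=(1,0,\dots,0,-1)$. For $i>j$, regard $a_{ij}$ as a flow on an arc from $j$ to $i$. By \eqref{eq:margins}, the net flow out of $j$ is
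\[
\sum_{i>j}a_{ij}-\sum_{l<j}a_{jl}=\mu_j+\nu_j-\lambda_j .
\]
So the off-diagonal entries form an integer flow of value one from $1$ to $d$ in an acyclic graph, that is, a single increasing path. Let $\epsilon_i=1$ if the path visits $i$, and $\epsilon_i=0$ otherwise. The diagonal entries are then $a_{jj}=\nu_j-\epsilon_j\ge0$ for $j<d$, and $a_{dd}=0$. Hence the lower triangular nonnegative solutions of \eqref{eq:margins} correspond bijectively to all the sequences $(\epsilon_2,\dots,\epsilon_{d-1})$.

Each sum in \eqref{eq:column} and \eqref{eq:ballot} involves only off-diagonal entries of one row or one column, and equals $0$ or $1$. Thus \eqref{eq:column} holds whenever $\mu_i>\mu_{i+1}$. Suppose that $\mu_i=\mu_{i+1}$, so that $2\le i\le d-2$. The case $j=i$ of \eqref{eq:column} reads $\epsilon_{i+1}\le\epsilon_i$. If this holds, the path can enter $i+1$ only from $i$. The sum on the left then vanishes for $j<i$, and the other cases follow.

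Likewise, \eqref{eq:ballot} holds whenever $\nu_j>\nu_{j+1}$. If $\nu_j=\nu_{j+1}$, the case $i=j$ reads $\epsilon_j\le\epsilon_{j+1}$. If this holds, the path can leave $j$ only towards $j+1$. The sum on the right then vanishes for $i>j$, and the other cases follow.
\end{proof}

\begin{example}
The empty word gives $c^{321}_{21,\,21}=2$, and the word $\le$ gives $c^{4321}_{321,\,211}=3$. The word $\le\,\ge$ gives $c^{54321}_{3211,\,3221}=5$, the five sequences being $000$, $010$, $011$, $110$ and $111$.
\end{example}

\subsection{Continued fractions}
We use the following theorem of Larcher \cite{Lar}, see also \cite{KS}. For every $K\ge3$ there is an integer $0<a<K$, coprime to $K$, such that the partial quotients of $K/a$ have sum $O\big(\frac{K}{\varphi(K)}\log K\log\log K\big)$. Here $\varphi$ is Euler's function, and $K/\varphi(K)=O(\log\log K)$.

\begin{theorem}\label{th:values}
The coefficient $c(t_w)$ is computable from $w$ in polynomial time. Every integer $K\ge2$ equals $c(t_w)$ for some word $w$, whose length is $O(\log K\,(\log\log K)^2)$ as $K\to\infty$.
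\end{theorem}

\begin{proof}
Let $a$ and $b$ count the sequences of Proposition \ref{prop:fence} which end in $0$ and in $1$, respectively. Then $c(t_w)=a+b$, and $(a,b)=(1,1)$ for the empty word. Appending $\le$ to $w$ replaces $(a,b)$ with $(a,a+b)$, and appending $\ge$ replaces it with $(a+b,b)$. This proves the first assertion.

These two moves invert the steps of the subtractive Euclidean algorithm. If $0<a<K$ is coprime to $K$, that algorithm takes $(a,K-a)$ to $(1,1)$ in $S-2$ steps, where $S$ is the sum of the partial quotients of $K/a$. Choose $a$ by Larcher's theorem and read the steps backwards.
\end{proof}

\begin{remark}
There are at most $8^n$ triples of size $n$, so almost all integers $K$ need size $\Omega(\log K)$. Theorem \ref{th:values} is therefore sharp up to the factor $(\log\log K)^2$.
\end{remark}

\section{LR coefficients modulo a prime and an almost linear reduction}\label{sec:residues}

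Throughout this section $p$ is a fixed prime, and implied constants may depend on $p$.

\subsection{The Steinberg character and numerical matchings}
\begin{definition}
Let $A_1,\dots,A_r,B$ be sets of $k$ nonnegative integers each. A \emph{numerical matching} is a tuple of bijections $f_j:B\to A_j$, $1\le j\le r$, such that
\[
f_1(y)+\dots+f_r(y)=y\qquad\text{for all }y\in B.
\]
Its \emph{sign} is $\sgn f_1\cdots\sgn f_r$, where all the sets carry their natural order.
\end{definition}

\begin{proposition}\label{prop:steinberg}
Suppose that $r=1+b(p-1)$ for an integer $b\ge0$. Put $\nu:=\kappa(B)$ and
\[
\lambda/\mu:=\kappa(A_1)*\dots*\kappa(A_r)*\underbrace{(p-1)\delta*\dots*(p-1)\delta}_{b}.
\]
Then $c^\lambda_{\mu\,\nu}$ is congruent modulo $p$ to the sum of the signs of all numerical matchings.
\end{proposition}

\begin{proof}
In $k$ variables, $\Delta\,s_{(p-1)\delta}=\prod_{i<j}(x_i^p-x_j^p)\equiv\Delta^p\pmod p$. Since $\mathbb F_p[x_1,\dots,x_k]$ is a domain, we get the classical congruence $s_{(p-1)\delta}\equiv\Delta^{p-1}$. Therefore
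\[
\Delta\,s_{\lambda/\mu}\equiv\Delta^{1+b(p-1)}\prod_{j=1}^r s_{\kappa(A_j)}=\prod_{j=1}^r\alt(A_j)\pmod p .
\]
Write $B=\{\beta_1>\dots>\beta_k\}$ and take the coefficient of $x_1^{\beta_1}\cdots x_k^{\beta_k}$. On the left it is $c^\lambda_{\mu\,\nu}$, by Subsection \ref{sub:alt}. On the right, expanding the determinants gives the stated sum.
\end{proof}

\begin{example}
Let $p=k=r=2$, $A_1=\{2,0\}$ and $A_2=\{3,0\}$. In two variables, $s_1s_2s_1=s_4+2s_{31}+s_{22}$. The monomials $x_1^5$, $x_1^4x_2$ and $x_1^3x_2^2$ occur in $(x_1^2-x_2^2)(x_1^3-x_2^3)$ with coefficients $1,0,-1$, which agree with $1,2,1$ modulo $2$.
\end{example}

\subsection{From circuits to weighted orientations}
\begin{definition}
A \emph{network} is a finite simple graph of maximum degree at most $4$, with a weight $\omega_e\in\{1,2,3\}$ on each edge $e$ and a demand $\tau_v\in\{0,1,2,3\}$ at each vertex $v$. An orientation is \emph{admissible} if, for every $v$, the edges directed into $v$ have total weight $\tau_v$.
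\end{definition}

\begin{proposition}\label{prop:network}
From a circuit $\Phi$ of size $s$ one constructs, in polynomial time, a network with $O(s)$ vertices and exactly $\#\Phi$ admissible orientations.
\end{proposition}

\begin{proof}
We first encode $\Phi$ by equations in $01$--variables, each stating that a sum of at most three distinct variables equals $1$. Rewrite $\Phi$ with $O(s)$ NOR gates. For a gate $z=\mathrm{NOR}(x,y)$, take three new variables $z_1,z_2,z_3$ and impose
\[
x+z_1+z=1,\qquad y+z_2+z=1,\qquad z_1+z_2+z_3=1 .
\]
For each value of $(x,y)$ there is exactly one solution, and it has $z=\mathrm{NOR}(x,y)$. Impose $z=1$ on the output, and $x+\bar x=1$, with a new variable $\bar x$, on each input $x$. Finally, replace each variable with $l>3$ occurrences by copies $x_1,\dots,x_l$, one for each occurrence, tied by $x_i+\bar x_i=1$ and $\bar x_i+x_{i+1}=1$ for $i<l$. The resulting system has $O(s)$ equations and $\#\Phi$ solutions. Every variable $y$ occurs in $m_y\in\{1,2,3\}$ equations.

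For each variable $y$, take two vertices $y^+,y^-$ of demand $m_y$, joined by a \emph{central} edge of weight $m_y$. For each equation $E$ in $|E|$ variables, take a vertex $E^+$ of demand $1$ and a vertex $E^-$ of demand $|E|-1$. Whenever $y$ occurs in $E$, add edges $y^+E^+$ and $y^-E^-$ of weight $1$.

Given an orientation, set $y=1$ if the central edge points to $y^+$, and $y=0$ otherwise. The demand at $y^\pm$ is met exactly when the central edge enters and all the other edges leave, or vice versa. Thus the values of the variables determine all the edges: $y^+E^+$ points to $E^+$ if and only if $y=1$, and $y^-E^-$ points to $E^-$ if and only if $y=0$. Each of the demands at $E^+$ and $E^-$ is now equivalent to the equation $E$.
\end{proof}

\subsection{Routing a network in a grid}
Let the network $G$ have $m\ge2$ vertices. Put
\[
h:=\lceil\sqrt{\log_2m}\,\rceil,\qquad q:=\lceil m^{1/h}\rceil,\qquad Q:=\{0,\dots,q-1\}^h ,
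\]
and let $|\cdot|$ denote the Euclidean norm. Since $q\le2m^{1/h}$, one has
\begin{equation}\label{eq:grid}
m\le q^h\le2^hm,\qquad q\le2^{h+1}.
\end{equation}

\begin{proposition}\label{prop:route}
One constructs, in polynomial time, a network $G'$ and a position $u_v\in Q$ for each of its vertices $v$, such that

$(a)$ $G$ and $G'$ have the same number of admissible orientations, and any two admissible orientations of $G'$ differ on an even number of edges;

$(b)$ $|u_v-u_{v'}|\le1$ whenever $v$ and $v'$ are adjacent;

$(c)$ each point of $Q$ is the position of at most $14hq$ vertices.
\end{proposition}

\begin{proof}
We recall the standard factorization of a permutation $\pi$ of a product $X\times Y$, see \cite{Ben}. Form a bipartite multigraph on two copies of $Y$ with one edge for each $z\in X\times Y$, joining the $Y$-coordinates of $z$ and $\pi(z)$. It is $|X|$-regular, so by K\"onig's theorem its edges can be properly coloured with the elements of $X$. Change the $X$-coordinate of each $z$ to its colour, then its $Y$-coordinate to that of $\pi(z)$, and then its $X$-coordinate to that of $\pi(z)$. Each of the three steps is a permutation, and the middle one permutes each slice $\{x\}\times Y$. By induction on $h$, every permutation of $Q$ is a product of $2h-1$ permutations, each of which changes only one fixed coordinate. The factorization is found in polynomial time.

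Place the vertices of $G$ at distinct points of $Q$, and split its edges greedily into $7$ matchings. For each matching, factor the involution of $Q$ which exchanges the ends of its edges. For each edge, follow one of its ends through the factors, moving by unit steps along straight segments. This gives a lattice walk between the two ends. Within one factor, a point of $Q$ is visited only by segments which start on the same axis-parallel line, and there are at most $q$ of them. Hence each point is visited at most $7(2h-1)q$ times in all. If a walk has odd length, repeat its first point once.

Now replace each edge, of weight $\omega$, by a path whose vertices are positioned along its walk. Give weight $\omega$ to the edges of the path and demand $\omega$ to its inner vertices. This defines $G'$, and $(b)$ is clear. A point is the position of at most $7(2h-1)q+5\le14hq$ vertices, which is $(c)$. The demands at the inner vertices say precisely that each path is directed from one end to the other. As every path has even length, $(a)$ follows.
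\end{proof}

\subsection{From orientations to numerical matchings}
Let $G'$ be as in Proposition \ref{prop:route}, let $k$ be its number of vertices, and put
\[
r:=1+6(p-1)\ge7,\qquad T:=4^h\cdot14hq .
\]
We denote by $\mathbf e_1,\dots,\mathbf e_r$ the canonical basis of $\mathbb Z^r$.

\begin{alg}\label{alg:numbers}[Construction of $A_1,\dots,A_r$ and $B$.]

\emph{Step 1}. Colour the edges of $G'$ properly and greedily with colours in $\{1,\dots,r\}$. At each vertex, add a \emph{half-edge}, having that vertex as its only end, for each missing colour. Edges and half-edges are together called \emph{links}. Each vertex $v$ now has exactly one link $e_j(v)$ of each colour $j$.

\emph{Step 2}. Give each link $e$ the position $u_e$ of one of its ends. At most $14hq$ links have a given colour and a given position; number them consecutively from $0$. Encode the residue of $u_e$ in $(\mathbb Z/4\mathbb Z)^h$, together with this number, as a \emph{tag} $\theta_e\in\{0,\dots,T-1\}$.

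\emph{Step 3}. For a link $e$ of colour $j$ and for a vertex $v$, define vectors in $\mathbb Z^h\times\mathbb Z\times\mathbb Z^r\times\mathbb Z$ by
\[
\phi(e):=(u_e,\ |u_e|^2,\ \theta_e\mathbf e_j,\ 0),\qquad
\psi(v):=\sum_{j=1}^r\phi(e_j(v))+(0,0,0,\tau_v).
\]
Let $A_j$ consist of $\phi(e)$ for all links $e$ of colour $j$, and of $\phi(e)+(0,0,0,\omega_e)$ for all edges $e$ of colour $j$. Let $B$ consist of all the $\psi(v)$.

\emph{Step 4}. Read each vector as the digits of an integer in mixed radix, the last coordinate being the least significant. In the four blocks of coordinates, use the radices $rq$, $rhq^2$, $T$ and $3r+1$, respectively.
\end{alg}

In a sum of $r$ vectors, one from each $A_j$, every coordinate is nonnegative and smaller than its radix. The same is true of $\psi(v)$. So no carries occur, and such a sum equals $\psi(v)$ as an integer if and only if it does so as a vector. All the integers constructed are smaller than
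\begin{equation}\label{eq:range}
R:=(rq)^h\cdot rhq^2\cdot T^r\cdot(3r+1)\le m\cdot2^{O(h)},
\end{equation}
where we have used \eqref{eq:grid}.

\begin{proposition}\label{prop:matching}
Each of the sets $A_1,\dots,A_r,B$ has $k$ elements. The numerical matchings are in bijection with the admissible orientations of $G'$, and they all have the same sign.
\end{proposition}

\begin{proof}
Let $v$ be a vertex and let $g_1,\dots,g_r$ be links of colours $1,\dots,r$. We claim that if $\sum_j\phi(g_j)$ agrees with $\psi(v)$ in the first three blocks, then $g_j=e_j(v)$ for all $j$.

Since $|u-u_v|^2=|u|^2-2u\cdot u_v+|u_v|^2$, the first two blocks give
\[
\sum_{j=1}^r|u_{g_j}-u_v|^2=\sum_{j=1}^r|u_{e_j(v)}-u_v|^2\le4 .
\]
The inequality holds because $v$ has at most four edges, each contributing at most $1$, while its half-edges contribute $0$. Hence $|u_{g_j}-u_{e_j(v)}|\le2+1<4$. The third block gives $\theta_{g_j}=\theta_{e_j(v)}$. So the positions of $g_j$ and $e_j(v)$ are congruent modulo $4$, and therefore equal. The two links also have the same colour and the same number, and the claim follows.

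A link is determined by its colour, position and tag, and $\omega_e\ne0$. Thus the vectors listed in $A_j$ are distinct. There are two for each edge and one for each half-edge of colour $j$, which makes $k$ in all. If $\psi(v)=\psi(v')$, the claim shows that $v$ and $v'$ have the same links. One of these is a half-edge, since $r>4$, and so $v=v'$. Hence $B$ has $k$ elements, and we identify it with the set of vertices.

Let $(f_1,\dots,f_r)$ be a numerical matching. By the claim, $f_j(v)$ is a vector contributed by $e_j(v)$. As $f_j$ is a bijection, the two vectors of an edge $e$ go to its two ends. Direct $e$ towards the end which receives $\phi(e)+(0,0,0,\omega_e)$. The last coordinate of $\sum_jf_j(v)=\psi(v)$ says that the weight entering $v$ is $\tau_v$. Conversely, every admissible orientation arises in this way from exactly one numerical matching.

Reversing an edge of colour $j$ changes $f_j$ by a transposition and leaves the other bijections unchanged. By Proposition \ref{prop:route}, $(a)$, all the signs agree.
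\end{proof}

\begin{theorem}\label{th:residues}
For every prime $p$ there is a polynomial time algorithm which, given a Boolean circuit $\Phi$ of size $s\ge2$, returns a triple $t$ of size $n\le s\cdot2^{O(\sqrt{\log s})}$ such that
\[
c(t)\equiv\pm\#\Phi\pmod p .
\]
In particular, deciding whether $p\nmid c(t)$ is $\mathsf{Mod}_p\mathsf P$-complete under many-one reductions.
\end{theorem}

\begin{proof}
Apply Propositions \ref{prop:network} and \ref{prop:route}, then Algorithm \ref{alg:numbers}, and let $t$ be the triple of Proposition \ref{prop:steinberg} with $b=6$. The congruence follows from Proposition \ref{prop:matching}. The three partitions have at most $(r+6)k$ rows and at most $rR+6pk$ columns. Moreover $k\le R$, because $B$ consists of $k$ nonnegative integers smaller than $R$. So $n=O(R)$, and the bound follows from \eqref{eq:range} with $m=O(s)$. Membership in $\mathsf{Mod}_p\mathsf P$ is given by the LR rule.
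\end{proof}

\section{The exponent in the complexity of LR and Kronecker coefficients}\label{sec:time}

Recall that $N=|\lambda|+|\mu|+|\nu|$. The upper bounds below are standard, and we include their proofs for comparison.

\begin{theorem}\label{th:time}
$(a)$ The coefficient $c^\lambda_{\mu\,\nu}$ of a triple of size $n$ can be computed in time $2^{O(n)}$. From the lists of nonzero parts, it can also be computed in time $\exp(O(\sqrt N))$.

$(b)$ Assume rETH, and fix a prime $p$ and $\varepsilon>0$. No bounded-error randomized algorithm decides whether $p\mid c^\lambda_{\mu\,\nu}$ in time $2^{O(n^{1-\varepsilon})}$, or in time $\exp(O(N^{1/2-\varepsilon}))$.
\end{theorem}

\begin{proof}
$(a)$ Work modulo the ideal spanned by the Schur functions whose shapes do not fit in the rectangle. The quotient has rank at most $2^n$. For $J\subseteq\{1,\dots,d\}$, let $F_J$ be the product of $s_\mu$ and the minor of the Jacobi--Trudi matrix of $\nu$ on the first $|J|$ rows and the columns $J$. Laplace expansion and the Pieri rule give $F_J$ from the $F_{J\setminus\{j\}}$ in time $4^nn^{O(1)}$. For $J=\{1,\dots,d\}$ we obtain $s_\mu s_\nu$.

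There are $\exp(O(\sqrt N))$ partitions of the integers up to $N$. So the Murnaghan--Nakayama recursion gives the character tables of $\mathfrak S_1,\dots,\mathfrak S_N$ in time $\exp(O(\sqrt N))$. If $|\lambda|=|\mu|+|\nu|$, it remains to evaluate
\[
c^\lambda_{\mu\,\nu}=\sum_{\alpha\vdash|\mu|,\ \beta\vdash|\nu|}\frac{\chi^\lambda(\alpha\cup\beta)\,\chi^\mu(\alpha)\,\chi^\nu(\beta)}{z_\alpha z_\beta},
\]
where $z_\alpha$ is the order of the centralizer of a permutation of cycle type $\alpha$.

$(b)$ Since $N\le3d(n-d)\le n^2$, it suffices to exclude the first running time. Suppose that it is achieved. Fix $\eta>0$, and take a $3$-CNF formula on $v$ variables with at most one solution. Each formula $\Phi$ given by (E2) has $\#\Phi\in\{0,1\}$ and is a circuit of size $O_\eta(v)$. Theorem \ref{th:residues} yields a triple $t$ of size at most $v^{1+o(1)}$ such that $\Phi$ is satisfiable if and only if $p\nmid c(t)$. This is decided in time $2^{o(v)}$, and $O(v)$ repetitions make the error small enough for a union bound over all the $\Phi$. The total time is $O(2^{2\eta v})$. As $\eta$ is arbitrary, (E1) contradicts rETH.
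\end{proof}

\begin{corollary}
The Kronecker coefficients of $\mathfrak S_M$ can be computed in time $\exp(O(\sqrt M))$. Under rETH, for every prime $p$ and every $\varepsilon>0$, their divisibility by $p$ cannot be decided in time $\exp(O(M^{1/2-\varepsilon}))$.
\end{corollary}

\begin{proof}
The upper bound comes from the character table, as above. If $|\lambda|=|\mu|+|\nu|$ and $M=2|\lambda|+1$, Murnaghan's theorem, in the form given in \cite[Section 3]{Pan}, states that $c^\lambda_{\mu\,\nu}$ is the Kronecker coefficient of $(M-|\lambda|,\lambda)$, $(M-|\mu|,\mu)$ and $(M-|\nu|,\nu)$. Here $M=N+1$, so Theorem \ref{th:time}, $(b)$, applies.
\end{proof}

\section{Equalities which are hidden in every LR rule}\label{sec:hidden}

\subsection{LR rules and the cost of an equality}
We take a combinatorial rule to mean a presentation as a $\SP$ function, as in \cite{IPP,Pan}.

\begin{definition}\label{def:rule}
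An \emph{LR rule} assigns to each triple $t$ of size $n$ a set $X(t)$ of binary strings, of a common length polynomial in $n$, such that $|X(t)|=c(t)$ and the relation $x\in X(t)$ is decidable in polynomial time.

An \emph{equality of size $n$} is a pair $(t,t')$ of triples in a common rectangle $d\times(n-d)$ with $c(t)=c(t')$. Let $\EQ$ be the set of all equalities. An equality is \emph{exhibited at cost $C$} in the rule $X$ if some Boolean circuit of size at most $C$ maps $X(t)$ bijectively onto $X(t')$.
\end{definition}

\begin{example}
LR tableaux, hives, puzzles and the cartons of \cite{TY} are LR rules. For LR tableaux, the bijections in \cite{ACM,PV2} exhibit all the equalities given by $\mathbb Z_2\times D_3$ at a cost polynomial in $n$.
\end{example}

\subsection{Equalities as certificates of parity}
We guess the value of a coefficient and certify it by an equality. This scheme is taken from \cite{CP}, where it is attributed to R. Williams.

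\begin{theorem}\label{th:hidden}
Assume that the polynomial hierarchy does not collapse. Then

$(a)$ $\EQ\notin\PH$;

$(b)$ for every LR rule and every polynomial $C$, there are infinitely many $n$ for which some equality of size $n$ is not exhibited at cost $C(n)$.
\end{theorem}

\begin{proof}
$(a)$ Suppose that $\EQ\in\Sigma_j$, with $j\ge1$. Given a circuit $\Phi$, let $t$ be the triple of Theorem \ref{th:residues} for $p=2$, and let $n$ be its size. By \eqref{eq:bound} and Theorem \ref{th:values}, $\#\Phi$ is odd if and only if
\[
c(t)=c(\emptyset,\emptyset;\emptyset),\quad\text{or}\quad c(t)=c(t_w)\ \text{for a word $w$ of length $O(n^3)$ with $c(t_w)$ odd}.
\]
Guess the alternative and the word $w$, and check the parity of $c(t_w)$ in polynomial time. Then place the two triples in a common rectangle and verify that they form an equality. This is a $\Sigma_j$ algorithm. Hence $\ParP\subseteq\Sigma_j$, and $\PH$ collapses by \eqref{eq:toda}.

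$(b)$ Suppose the contrary for a rule $X$. After adding a constant to $C$, every equality of size $n$ is exhibited at cost $C(n)$. We claim that $c(t)=c(t')$ if and only if there are two circuits of size at most $C(n)$, one mapping $X(t)$ injectively into $X(t')$, and the other mapping $X(t')$ injectively into $X(t)$. Indeed, two such injections force the cardinalities to agree. Conversely, one applies the assumption to $(t,t')$ and to $(t',t)$.

That a given circuit is such an injection is a universal statement about pairs of strings, and each pair is checked in polynomial time. So $\EQ\in\Sigma_2$, contradicting $(a)$.
\end{proof}

\begin{remark}
The argument is quantitative. For a circuit of size $s$, the equality used in the proof has size at most $s^{2+o(1)}$. Suppose that, for some $0<\varepsilon<1/2$, a rule exhibited all equalities at cost $2^{O(n^{1/2-\varepsilon})}$. Then the parity of $\#\Phi$ would have a $\Sigma_2$ algorithm running in time $2^{O(s^{1-\varepsilon})}$.
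\end{remark}

\begin{remark}
An unconditional proof of Theorem \ref{th:hidden}, $(b)$, would show that not all $\SP$ functions are computable in polynomial time. For if they were, one could compute the lexicographic rank of an element of $X(t)$, and the element of the same rank in $X(t')$, at polynomial cost. We also point out two limits of the theorem. It proves that hidden equalities exist, but does not name an explicit family of them. Nor does it decide whether the commutativity symmetry itself needs $\Omega(d^3)$ arithmetic operations, a question raised by Pak and Vallejo in \cite[Section 7]{PV1}.
\end{remark}

\end{document}
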